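\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[The Energy Identity]{The Energy Identity along a Codimension Four Singular Set for Manifolds with Bounded Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A noncollapsed sequence of $n$-manifolds with bounded Ricci curvature subconverges away from a singular set of codimension four. Jiang and Naber showed that the curvature stays bounded in $L^2$. Part of this energy can be left behind on the singular set, and one wants to know what carries it. For Yang--Mills connections, Naber and Valtorta answered with two theorems: the Hessian of the curvature is bounded in $L^1$, and the density of the lost energy is a finite sum of energies of four dimensional bubbles. The second statement is called the energy identity. We study the Riemannian versions of both.

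The first is true for noncollapsed Einstein manifolds of every dimension. We use an idea of Smith and Uhlenbeck. By an improved Kato inequality, a fractional power of the curvature is a subsolution, and this power grows too slowly to feel a set of codimension four. With only a bound on the Ricci curvature, the same estimate shows that all of the lost energy is carried by bubbles, with an explicit rate.

The energy identity for bounded Ricci curvature is nevertheless false for every $n\ge5$, because these bubbles need not be four dimensional. Our counterexamples are smooth and complete, and their Ricci curvature tends to zero uniformly. The identity also fails for Ricci-flat orbifolds. We do not decide it for smooth, exactly Einstein manifolds.
\end{abstract}
\maketitle

\section{Introduction}

We consider complete pointed Riemannian manifolds $(M^n,g,p)$, $n\ge4$, with
\begin{equation}\label{E:class}
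|\Ric|\le n-1,\qquad \Vol B_1(p)\ge v>0 .
\end{equation}
A sequence $(M_i,g_i,p_i)$ of these subconverges to a space whose singular set $\mathcal S$ has codimension at least four \cite{CN}. Jiang and Naber \cite{JN} proved that $\mathcal S$ is $(n-4)$-rectifiable and that $\int_{B_1(p)}|\Rm|^2\le C(n,v)$. Along a subsequence, the measures $|\Rm_i|^2dv_i$ therefore converge. The restriction of the limit to $\mathcal S$ is $e\,\mathcal H^{n-4}$ for a locally bounded function $e$.

A \emph{bubble} is a subsequential pointed limit of $(M_i,\lambda_i^{-2}g_i,x_i)$ which is not flat on its regular set. Here $\lambda_i\to0$ and $d(x_i,p_i)$ is bounded. A bubble is \emph{split} if it is isometric to $\R^{n-4}\times Z$, and its energy is then $E(Z)=\int_Z|\Rm|^2$. The \emph{energy identity} asserts that for $\mathcal H^{n-4}$-almost every $x\in\mathcal S$ there are split bubbles with
\begin{equation}\label{E:identity}
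e(x)=E(Z_1)+\dots+E(Z_m).
\end{equation}
We take this in a weak form: bubbles may be repeated, and need not be located at $x$.

For $n=4$ the identity comes from the bubble tree analysis of Bando \cite{Bando} and Anderson--Cheeger \cite{AC}. Naber and Valtorta proved its analogues in all dimensions for Yang--Mills connections \cite{NV1} and for harmonic maps \cite{NV2}. In \cite{NV1} they also bounded the Hessian of the curvature in $L^1$. The closest Riemannian results for $n\ge5$ are in \cite{JN}: each neck region carries little energy, and $\nabla\Rm$ is bounded in $L^{4/3}$ on Einstein manifolds. The metrics of \cite{CR,Li,Sz} show that an individual bubble need not split, but not that this affects $e$. As far as we know, both \eqref{E:identity} and the Hessian bound have been open for $n\ge5$. We do not know a printed statement of \eqref{E:identity} as a formal conjecture. It is different from the conjecture of the same name for scalar curvature \cite[Conjecture 2.20]{Naber}.

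Let $r(x)$ be the harmonic radius. This is the supremum of the $r\le1$ such that $B_r(x)$ has harmonic coordinates with $|g_{ij}-\delta_{ij}|+r|\partial g_{ij}|\le10^{-3}$. It is a $1$-Lipschitz function. Put
\[
q=\frac{n-3}{n-2}.
\]
Section 2 contains the Kato inequality, and in Section 3 we prove:

\medskip
\noindent\textbf{Theorem \ref{T:power} and Corollary \ref{C:hessian}.}
\emph{If \eqref{E:class} holds, then with $C=C(n,v)$ and for every $\delta>0$,
\[
\int_{B_1(p)}|\Rm|^q\,r^{2q-4}\le C,\qquad
\int_{B_1(p)\cap\{r^2|\Rm|\le\delta\}}|\Rm|^2\le C\delta^{\frac{n-1}{n-2}} .
\]
If in addition $g$ is Einstein, then $\int_{B_1(p)}|\nabla^2\Rm|\le C$.}
\medskip

The idea is that of Smith and Uhlenbeck \cite{SU}, who pass a fractional power of the Yang--Mills curvature across a codimension four set without choosing a gauge. Here $|\Rm|^q$ has size at most $r^{-2q}$, while the Green function of such a set has size $r^{-2}$. Improved Kato inequalities were used earlier at isolated singularities and ends \cite{BKN}. Our test function is related to the Green functions of \cite{JN} and to Aikawa's integrability condition \cite{Ai}.

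Thus all of $e$ is carried by bubbles, and what remains is whether they split. Sections 4 to 6 prove:

\medskip
\noindent\textbf{Theorem \ref{T:main}.}
\emph{For each $n\ge5$ there are complete smooth $n$-manifolds with $\sup|\Ric_i|\to0$, converging without collapse to a flat cone $\R^{n-4}\times\R^4/\Gamma$, for which \eqref{E:identity} fails almost everywhere on the singular set.}
\medskip

In Section 4 we insert an Atiyah--Hitchin manifold into a Gibbons--Hawking space. With matching orientations this is the hyperk\"ahler gluing of Sen \cite{Sen} and Foscolo \cite{Fo}. We use the opposite orientation. This produces a small attraction between the Gibbons--Hawking centers, which we balance by letting the centers revolve as a fifth coordinate varies. The result is a Ricci-flat $5$-orbifold which does not split, and whose curvature energy is spread evenly along that coordinate. Section 5 resolves its singular line, using the moving centers of Ruback \cite{Ru} and a version of Biquard's obstruction calculation \cite{Bi}. Section 6 counts the energy.

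Appendix A collects the facts about hyperk\"ahler spaces, and its notation is used from Section 4 on. It includes a Liouville theorem, again proved with a fractional power. Appendix B contains the linear estimate, and Appendix C the calculation with moving centers. Throughout, $\Delta=\dv\nabla$.

\section{Improved Kato Inequalities}

The following inequality is known \cite{CGH}. A version with a slightly weaker constant is in \cite{SU}, whose method of proof we follow.

\begin{theorem}\label{T:kato}
Let $n\ge4$, and let $T$ be a closed and coclosed $2$-form with values in a bundle with a metric connection. Then
\begin{equation}\label{E:kato}
|\nabla T|^2\ge\Big(1+\frac1{n-2}\Big)\big|d|T|\big|^2 .
\end{equation}
If moreover $|\nabla^*\nabla T|\le u|T|$, then $-\Delta|T|^q\le qu|T|^q$ weakly.
\end{theorem}

\begin{proof}
Choose an orthonormal frame with $e_1$ in the direction of $\nabla|T|$, so that $|d|T||\le|\nabla_1T|$. For $i,j>1$ the equations give
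\[
\nabla_1T_{ij}=\nabla_iT_{1j}-\nabla_jT_{1i},\qquad
\nabla_1T_{1j}=-\sum_{i\ne1,j}\nabla_iT_{ij}.
\]
Each right side has at most $n-2$ terms, and no component of $\nabla T$ is used twice. Hence $|\nabla_1T|^2\le(n-2)\sum_{i>1}|\nabla_iT|^2$, which proves \eqref{E:kato}. It follows that $|T|\Delta|T|\ge(1-q)|d|T||^2-u|T|^2$. This is the second claim where $T\ne0$. It extends over the zeros by taking the limit of $\max(|T|^q,c)$ as $c\downarrow0$.
\end{proof}

We have no control of $\nabla\Ric$, so we need an approximate form of this statement.

\begin{lemma}\label{L:local}
For every $\delta>0$ there is $\ep(n,\delta)>0$ with the following property. Suppose $B_8$ has harmonic coordinates with $|g_{ij}-\delta_{ij}|+|\partial g_{ij}|\le10^{-3}$. Suppose $w=\|\Rm\|_{L^2(B_4)}\le\ep$, and $|\Ric|\le\ep w$ on $B_4$. Then
\begin{gather}
\|\Rm\|_{L^2(B_1)}^q\le\delta w^q+C(n)\int_{B_2}|\Rm|^q,\label{E:local1}\\
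-\int|\Rm|^q\Delta\psi\le\delta w^q\sup|\Delta\psi|\qquad\text{for }0\le\psi\in C^2_c(B_2).\label{E:local2}
\end{gather}
\end{lemma}

\begin{proof}
Take counterexamples with $\ep_i\to0$. By elliptic regularity the metrics subconverge in $C^1_{loc}(B_4)$, and the limit is flat. Regard $T_i=\Rm_i/w_i$ as a bundle valued $2$-form. By the Bianchi identity it is closed, and its codifferential is a linear expression in $\nabla(\Ric_i/w_i)$. Hence $(d+d^*)T_i\to0$ in $H^{-1}_{loc}$, where $d+d^*$ is the operator of the limit metric. The elliptic estimate and Rellich's lemma give a subsequence converging strongly in $L^2_{loc}(B_4)$ to a closed and coclosed $T$.

By Theorem \ref{T:kato}, $|T|^q$ is subharmonic. So $\sup_{B_1}|T|^q\le C\int_{B_2}|T|^q$, and \eqref{E:local1} holds for large $i$. If \eqref{E:local2} fails, normalize $\sup|\Delta\psi_i|=1$. Then $\psi_i$ subconverges weakly in $W^{2,2}$ to some $\psi\ge0$, and $\Delta\psi_i\to\Delta\psi$ weakly$^*$ in $L^\infty$. Since $|T_i|^q\to|T|^q$ in $L^1_{loc}$, we get $-\int|T|^q\Delta\psi\ge\delta$. This contradicts subharmonicity.
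\end{proof}

\section{Bounds on a Fractional Power of the Curvature}

In this section \eqref{E:class} holds, and constants depend on $n$ and $v$. We use the $L^2$ curvature estimate and the weak $L^4$ estimate for the harmonic radius from \cite[Section 1.1]{JN}. After scaling and volume comparison, they say that for $x\in B_4(p)$ and $0<s\le R\le10$,
\begin{equation}\label{E:JN}
\int_{B_R(x)}|\Rm|^2\le CR^{n-4},\qquad
\Vol\big(B_R(x)\cap\{r<s\}\big)\le Cs^4R^{n-4}.
\end{equation}
Fix a cutoff $0\le\eta\le1$ which equals $1$ on $B_{5/4}(p)$, is supported in $B_{3/2}(p)$, and satisfies $|\nabla\eta|+|\Delta\eta|\le C$ \cite{CC}.

\begin{lemma}\label{L:test}
There is a $C^2$ function $\varphi\ge0$ such that on $B_2(p)$
\[
\varphi+r|\nabla\varphi|+r^2|\Delta\varphi|\le Cr^{2q-2},\qquad
-\Delta(\eta\varphi)\ge\eta\,r^{2q-4}-Cr^{2q-3}.
\]
\end{lemma}

\begin{proof}
Let $a=4-2q\in(2,3]$. Let $F$ be $r^{-a}$ times a Lipschitz cutoff which equals $1$ on $B_2(p)$ and is supported in $B_3(p)$. By \eqref{E:JN} and the Lipschitz bound on $r$,
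\[
R^{-n}\int_{B_R(x)}F\le C\min\big(R^{-a},r(x)^{-a}\big).
\]
Put $\varphi=\int_0^1e^{t\Delta}F\,dt$. Then $-\Delta\varphi=F-e^\Delta F$, and $0\le e^\Delta F\le C$. By the standard heat kernel bounds, the kernel of $\int_0^1e^{t\Delta}dt$ is at most $Cd^{2-n}$ and its gradient is at most $Cd^{1-n}$. Summing over dyadic $R$, for $m=0,1$,
\[
|\nabla^m\varphi|(x)\le C\sum_RR^{2-m}\min\big(R^{-a},r(x)^{-a}\big)\le Cr(x)^{2-m-a}.
\]
The last step needs $a>2$, that is, $q<1$. Both claims follow.
\end{proof}

\begin{theorem}\label{T:power}
If \eqref{E:class} holds, then $\int_{B_1(p)}|\Rm|^q\,r^{2q-4}\le C(n,v)$.
\end{theorem}

\begin{proof}
Choose a maximal set of points $x_j\in B_2(p)$ for which the balls $B_{r_j/3}(x_j)$ are disjoint, where $r_j=r(x_j)/100$. The balls $B^j=B_{r_j}(x_j)$ cover $B_2(p)$. The balls $4B^j$ have bounded overlap, and two which meet have comparable radii. Put
\[
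w_j=r_j^{2-n/2}\|\Rm\|_{L^2(4B^j)},\qquad \bar w_j=r_j^{2-n/2}\|\Rm\|_{L^2(B^j)}.
\]
From \eqref{E:JN},
\begin{equation}\label{E:sums}
w_j\le C,\qquad\sum r_j^{n-4}w_j^2\le C,\qquad\sum r_j^{n-3}\le C.
\end{equation}
Fix $\delta>0$, and take $\ep$ from Lemma \ref{L:local}. Call $j$ good if $w_j\le\ep$ and $(n-1)r_j^2\le\ep w_j$. For such $j$ the lemma applies after rescaling. Since $2q\ge1$, \eqref{E:sums} gives
\begin{equation}\label{E:bad}
\sum_{j\text{ not good}}r_j^{n-4}w_j^q\le C_\delta .
\end{equation}
With $\eta_j=\eta(x_j)$, define the finite quantities
\[
I=\int\eta|\Rm|^qr^{2q-4},\qquad J=\sum\eta_jr_j^{n-4}w_j^q .
\]
Note that $\eta$ varies by at most $Cr_j$ over $4B^j$ and its neighbors. By the last sum in \eqref{E:sums}, this variation costs only an additive constant below.

If $\eta_j\ne0$, then $w_j^q\le C\sum\bar w_i^q$, summed over the $B^i$ which meet $4B^j$. So \eqref{E:local1} and \eqref{E:bad} give
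\[
J\le C\sum\eta_ir_i^{n-4}\bar w_i^q+C\le C\delta J+CI+C_\delta .
\]
Next, use the harmonic coordinates to construct a partition of unity $\chi_j$ on $B_2(p)$, subordinate to the $2B^j$, with $r_j|\nabla\chi_j|+r_j^2|\Delta\chi_j|\le C$. The functions $\psi_j=\chi_j\eta\varphi$ satisfy $|\Delta\psi_j|\le C(\eta_j+r_j)r_j^{2q-4}$. By Lemma \ref{L:test}, \eqref{E:local2} and \eqref{E:bad},
\[
I\le C-\sum_j\int|\Rm|^q\Delta\psi_j\le C\delta J+C_\delta .
\]
The constants $C$ do not depend on $\delta$. For small $\delta$, the two inequalities bound $J$ and then $I$.
\end{proof}

\begin{corollary}\label{C:hessian}
If \eqref{E:class} holds, the integral of $|\Rm|^2$ over $B_1(p)\cap\{r^2|\Rm|\le\delta\}$ is at most $C\delta^{(n-1)/(n-2)}$. If $g$ is also Einstein, then $\int_{B_1(p)}|\nabla^2\Rm|\le C(n,v)$.
\end{corollary}

\begin{proof}
On the first set, $|\Rm|^2\le\delta^{2-q}|\Rm|^qr^{2q-4}$. An Einstein metric has scale invariant bounds on all derivatives on $4B^j$. Linear elliptic estimates for $\nabla^*\nabla\Rm=\Rm*\Rm$ then give $|\nabla^2\Rm|\le Cr_j^{-4}w_j$ on $B^j$. Since $w_j\le Cw_j^q$, the integral is at most $CJ$.
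\end{proof}

\begin{remark}
The bound on $J$ shows that the balls with $w_j\le\delta$ hold at most $C\delta^{2-q}$ of the energy in $B_1(p)$. A sequence of the other balls, with radii tending to zero, subconverges to a piece of a bubble. In this sense all of $e$ is carried by bubbles.
\end{remark}

\section{Bubbles which Do Not Split: The Orbifold Case}

\begin{theorem}\label{T:string}
For every large integer $k$ there is a complete Ricci-flat $5$-orbifold $(N,G)$ with an isometric $\R$-action, and a function $y$ which the action translates, such that the following hold.
\begin{enumerate}
\item[(a)] The singular set is one orbit $\gamma$, with normal model $\mathbb C^2/\mathbb Z_k$, $\mathbb Z_k\subset SU(2)$. Its length $\ell$ per unit of $y$ satisfies $1\le\ell\le1+C/k$.
\item[(b)] The energy $E_*=\int_{0\le y\le1}|\Rm|^2$ satisfies $0<E_*\le C$.
\item[(c)] The tensors $\nabla y$, $\nabla^2y$ and $\Rm$ are bounded, and $|\Rm|=O(d(\cdot,\gamma)^{-5/2})$. The tangent cone at infinity is $\R\times\R^4/\Gamma$, where $|\Gamma|=4k+8$, and $y$ blows down to the first coordinate.
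\item[(d)] The regular set has no nonzero parallel vector field.
\end{enumerate}
The constant $C$ in \textup{(a)} and \textup{(b)} does not depend on $k$.
\end{theorem}

The proof occupies this section. Put $\ep=1/k$ and
\[
V_\pm=\frac1{2|x\mp e_1|},\qquad V_0=V_++V_-,\qquad V=V_0+\frac{2\ep}{|x|},\qquad x\in\R^3 .
\]
Note that $V_0=1+O(|x|^2)$. The Gibbons--Hawking metric $g_0=g[V_0,\theta_0]$, with circles of period $2\pi$, is the Eguchi--Hanson metric. We call its circle $\{x=0\}$ the equator.

\subsection*{The approximate solution}
Let $P$ be the $\R/2\pi\ep\mathbb Z$ bundle over $\R^3\setminus\{0,\pm e_1\}$ with connection $\theta$, where $d\theta=*dV$. It exists because the three fluxes are $4$, $k$ and $k$ times $-2\pi\ep$. The metric $g[V,\theta]$ extends over $\pm e_1$ with orbifold points $\mathbb C^2/\mathbb Z_k$.

Near $0$, identify $P$ with the bundle in the Atiyah--Hitchin model, scaled by $\ep$, in such a way that $\theta=\theta_*+\vartheta$. Here $d\theta_*=*d(2\ep/|x|)$, and $\vartheta=O(|x|^2)$ is the radial gauge primitive of $*dV_0$. The model has two commuting involutions. The first, $\iota$, covers $x\mapsto-x$ and reverses $\theta_*$. The second, $\sigma$, is the half turn about the $e_1$ axis and preserves $\theta_*$. They act on $\vartheta$ with the same signs. As the base is simply connected, they extend to $P$ with $\iota^*\theta=-\theta$ and $\sigma^*\theta=\theta$.

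Let $X$ be the vector field dual, in $g[V,\theta]$, to
\begin{equation}\label{E:X}
X^\flat=x_3\theta+V(x_1dx_2-x_2dx_1)-(V_+-V_-)\,dx_2 .
\end{equation}
Near $\pm e_1$ this is the radial primitive of the flat form $\omega^3$ plus a smooth form, so $X$ is smooth in the orbifold charts. It is preserved by $\iota$ and reversed by $\sigma$. For $U=1/|x|$ one has
\[
x_3*dU+d\big(U(x_1dx_2-x_2dx_1)\big)=U\,dx_1\wedge dx_2 .
\]
Applying this at each pole gives $dX^\flat=\omega^3$. Also $d^*X^\flat=0$, since the horizontal part of \eqref{E:X} is a sum of rotation fields with radial coefficients. Therefore
\[
\nabla X=K+\tfrac12\omega^3,\qquad K=\tfrac12\mathcal L_Xg[V,\theta],\qquad \tr K=0,\qquad\dv K=0 .
\]
We keep the names $X$ and $K$ for their limits on the Eguchi--Hanson space as $\ep\to0$. There,
\begin{equation}\label{E:notexact}
K\ne\nabla Y\quad\text{for every vector field $Y$ on an open set.}
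\end{equation}
Otherwise $\nabla(X-Y)=\frac12\omega^3$ is parallel, so the curvature annihilates $X-Y$. The Eguchi--Hanson curvature annihilates no nonzero vector, so $X=Y$, which is absurd. In particular $K\ne0$.

Let $\chi(|x|)$ be a cutoff which equals $1$ for $|x|\le\frac14$ and $0$ for $|x|\ge\frac12$. Put
\[
W=V-\frac{4\ep\chi}{|x|}.
\]
For $\ep\ll|x|\le\frac14$ we have $g[W,\theta]=g[1-2\ep/|x|,\theta_*]+O(|x|^2)$. Divide by $\iota$. On $\sqrt\ep\le|x|\le2\sqrt\ep$, interpolate with a radial cutoff between $g[W,\theta]$ and $\ep^2$ times the Atiyah--Hitchin metric, and cut $X$ off to zero. We obtain a complete orbifold $(M_\ep,g_\ep)$ with one singular point and one end. Let $\rho=\min(|x|,|x|^{1/2})$, extended over the Atiyah--Hitchin core so as to be comparable to $\ep$ there.

The potential $V$ has no dipole term. So at infinity $g_\ep$ differs by $O(\rho^{-4})$ from a flat cone $\R^4/\Gamma$ with $|\Gamma|=2(2k+4)$. Moreover $X=X_\infty+O(\rho^{-3})$, where $X_\infty$ is a rotation of the cone. Hence $K=O(\rho^{-4})$. For $\rho\le1$ we have $X=O(\rho)$. These estimates may be differentiated.

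Let $\phi_t$ be the flow of $X$. On $N=\R\times M_\ep$ define
\[
G_0=dy^2+\phi_{\kappa y}^*g_\ep,\qquad\kappa^2=\mu\ep,
\]
where $\mu$ lies in a fixed compact interval of $(0,\infty)$. This metric is preserved by the $\R$-action $(y,m)\mapsto(y+t,\phi_{-\kappa t}m)$ and by the map $(y,m)\mapsto(-y,\sigma m)$. A tensor preserved by both is called \emph{invariant}. We extend $\rho$ and $|x|$ invariantly from $\{y=0\}$.

Unwrap the circle, or pass to the orbifold chart, on a ball of radius $c\rho$, and rescale the ball to unit size. In suitable coordinates $G_0$ is then uniformly bounded in $C^3$. To see this on the end, use coordinates rotating with $X_\infty$. In them, $G_0$ minus the flat metric is $O(\rho^{-3})$ together with all its derivatives. Using scale invariant H\"older norms on these balls, set
\[
\|h\|_2=\sup\rho^{1/2}\|h\|_{C^{2,\alpha}},\qquad\|f\|_0=\sup\rho^{5/2}\|f\|_{C^{0,\alpha}}
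\]
for invariant symmetric $2$-tensors.

Suppose a sequence of invariant tensors is bounded in one of these norms as $\ep\to0$. Its local lifts subconverge away from $x=0$. The limit is independent of $y$ because $\kappa\to0$, and is circle invariant because the period tends to zero. We regard it as a tensor on $\R$ times the Eguchi--Hanson space minus the equator.

\begin{lemma}\label{L:error}
We have $\|\Ric(G_0)\|_0\le C\ep$. As $\ep\to0$, the tensor $\ep^{-1}\Ric(G_0)$ converges away from the equator to
\[
\mathcal E=\Ric'_{g_0}(h_1)-\mu\big(S_X+|K|^2dy^2\big),
\]
where $h_1=-4\chi|x|^{-1}(|dx|^2-V_0^{-2}\theta_0^2)$ and $S_X=\mathcal L_XK-2K^2$.
\end{lemma}

\begin{proof}
We use \eqref{E:gauss}. For $|x|\le\sqrt\ep$ the metric is Ricci-flat. In the interpolation region, the Ricci tensor is $O(1+\kappa/\rho)=O(\ep\rho^{-2})$.

For $2\sqrt\ep\le|x|\le\frac14$, the metric $g_\ep$ depends smoothly on two perturbations of the flat metric. One is $(-2\ep/|x|,\theta_*)$, of size $\ep/\rho$. The other is $(V_0-1,\vartheta)$, of size $\rho^2$. The metric is Ricci-flat when either is switched off, so $\Ric(g_\ep)=O(\rho^{-2}\cdot\ep\rho^{-1}\cdot\rho^2)$. For $\frac14\le|x|\le\frac12$ it is clearly $O(\ep)$. In both regions $g_\ep-g[V,\theta]=O(\ep/\rho)$. So the mixed terms in \eqref{E:gauss} are $O(\kappa\ep\rho^{-2})$, and the remaining terms are $O(\kappa^2)$.

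For $|x|\ge\frac12$ we have exactly $\Ric(G_0)=-\kappa^2(S_X+|K|^2dy^2)$. This tensor and its first derivative are $O(\ep\rho^{-4})$. Altogether,
\[
|\Ric(G_0)|+\rho|\nabla\Ric(G_0)|\le C\ep\min(\rho^{-2},\rho^{-3}).
\]
Finally, away from the equator $\ep^{-1}(g_\ep-g[V,\theta])\to h_1$, and $g[V,\theta]$ is Ricci-flat. This gives the limit.
\end{proof}

\subsection*{The obstruction}
On the Eguchi--Hanson space, the function $f=|x-e_1|+|x+e_1|$ is smooth and $\Delta f=4$. Hence
\[
o=g_0-\nabla^2f
\]
is trace free and divergence free, and $Lo=0$. It is $O(\rho^{-4})$, because $f=2|x|+O(|x|^{-1})$ and the Hessian of $2|x|$ on the cone is the metric. The gradient of $f$ vanishes along the equator. So $o(\mathbf t,\mathbf t)=1$ for its unit tangent $\mathbf t$.

Write $(h,h')=\int_{\R^3}\langle h,h'\rangle V\,dx$, where the integrand is evaluated at $y=0$ and averaged over the circle. In the limit this is $1/2\pi$ times the $L^2$ product of $g_0$.

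\begin{lemma}\label{L:force}
$(\mathcal E,o)=2\mu(K,K)-16\pi$.
\end{lemma}

\begin{proof}
Integrate \eqref{E:lin} against $o$ over $\{|x|>s\}$. Only boundary terms remain. Since $V_0=1+O(|x|^2)$, the leading terms of $\dv h_1$ and $\frac12d\tr h_1$ cancel, and $Bh_1=O(|x|^{-1})$. The only term which survives as $s\to0$ is
\[
\frac12\int_{|x|=s}\langle\partial_{|x|}h_1,o\rangle\longrightarrow
\frac12\cdot4\cdot4\pi\cdot\big(\tr o-2o(\mathbf t,\mathbf t)\big)=-16\pi .
\]
By \eqref{E:S}, $\tr S_X=0$ and $\dv S_X=\frac12d|K|^2$. Therefore
\[
(S_X,o)=-(S_X,\nabla^2f)=\tfrac12(d|K|^2,df)=-2(K,K).
\]
We must check the boundary term at infinity in the middle step. On a large sphere, $S_X=\mathcal L_{X_\infty}K+O(\rho^{-8})$. The radial-radial component of the first term is the $X_\infty$ derivative of a function, so its integral vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:string}]
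Put $\mu_0=8\pi/(K,K)$, and let $\mu\in[\mu_0/2,2\mu_0]$. Let $\hat o$ be $o$ times a nonzero, nonnegative radial cutoff supported in $2<|x|<3$. We regard it as an invariant tensor on $N$ by keeping its coefficients in the coframe $dx^a,\theta$. By Theorem \ref{T:linear} of Appendix B, the operator $h\mapsto Lh+(h,\hat o)\hat o$ has a uniformly bounded inverse.

For $G=G_0+h$ we use DeTurck's operator
\[
\Phi(h)=\Ric(G)-\tfrac12\mathcal L_\zeta G,\qquad\zeta^c=G^{ab}\big(\Gamma^c_{ab}(G)-\Gamma^c_{ab}(G_0)\big).
\]
It has the form $\Phi(h)=\Ric(G_0)+Lh+Q(h)$. Here $Q$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients smooth in $h$. Since $\rho\ge c\ep$,
\[
\|Q(h)-Q(h')\|_0\le C\ep^{-1/2}(\|h\|_2+\|h'\|_2)\|h-h'\|_2
\]
on a ball of radius $c\sqrt\ep$. By Lemma \ref{L:error} and the contraction principle, the equation
\begin{equation}\label{E:modified}
\Phi(h)+(h,\hat o)\hat o=0
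\end{equation}
has exactly one solution in such a ball, and $\|h\|_2\le C\ep$. The solution is smooth by elliptic regularity. Uniqueness and local compactness show that $(h,\hat o)$ is continuous in $\mu$.

Fix $\mu$ and let $\ep\to0$. A subsequence of $h/\ep$ converges to some $h_\infty=O(\rho^{-1/2})$ with
\[
\mathcal E+Lh_\infty+(h_\infty,\hat o)\hat o=0 .
\]
The equator has codimension three, so cutting $o$ off at distance $s$ from it gives an error $O(s^{3-2-1/2})$. The error at infinity also tends to zero. Thus $(Lh_\infty,o)=0$, and Lemma \ref{L:force} gives
\[
(h_\infty,\hat o)(\hat o,o)=16\pi(1-\mu/\mu_0).
\]
So for small $\ep$, the number $(h,\hat o)$ has opposite signs at the two ends of the interval. Choose $\mu$ where it vanishes.

Now $\Ric(G)=\frac12\mathcal L_\zeta G$, and we argue as in \cite{FLW}. The Bianchi identity gives $\Delta\zeta+\Ric(\zeta)=0$. Hence $\Delta|\zeta|^2+\zeta(|\zeta|^2)=2|\nabla\zeta|^2$. The function $|\zeta|^2$ is invariant and tends to zero as $\rho\to\infty$, so it vanishes by the maximum principle. Thus $G$ is Ricci-flat.

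\emph{Proof of \textup{(b)}.} We have $|\Rm|\le C\min(\rho^{-2},\rho^{-5/2})$. The set $\{s\le\rho\le2s,\ 0\le y\le1\}$ has volume at most $C\ep s^3$ for $c\ep\le s\le1$, and at most $C\ep s^4$ for $s\ge1$. Summing gives $E_*\le C$. Also $E_*>0$, since $G$ is locally close to $dy^2+g_0$.

\emph{Proof of \textup{(a)} and \textup{(c)}.} The upper bound on $\ell$ and the pointwise bounds follow from $\|h\|_2\le C\ep$. Since $\zeta=0$, the function $\Delta_Gy$ is the $G$-trace of the $G_0$-Hessian of $y$, which is $O(\rho^{-4})$. As in Appendix B, there is then a harmonic function $u$ with $u-y$ invariant and $O(\rho^{-1/2})$. The invariant function $|\nabla u|^2$ is subharmonic and tends to $1$ at infinity, so $|\nabla u|\le1$. Hence
\begin{equation}\label{E:noshortcut}
d(m,m')\ge|y(m)-y(m')|-C_k ,
\end{equation}
and in particular $\ell\ge1$.

On $\{\rho\ge R\}$ the metric is flat up to a factor $1+O(R^{-1/2})$. Given a path which enters $\{\rho<R\}$, replace the part between its first entry and its last exit by a path in $\{\rho=R\}$. By \eqref{E:noshortcut}, this can be done at the cost of the same factor and an additive constant. This identifies the tangent cone at infinity.

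\emph{Proof of \textup{(d)}.} Suppose there are unit parallel fields for a sequence $\ep\to0$. Work near $y=0$ on a fixed ball in the local cover of $\{2<|x|<3\}$. There $G=dy^2+\phi_{\kappa y}^*g_0+O(\kappa^2)$ in $C^2$. The curvature annihilates a parallel field, and it annihilates $\partial_y$ up to $O(\kappa)$. So, up to sign, the field is $(1+O(\kappa^2))\partial_y-\kappa Y$, with $Y$ bounded and tangent to the slice. Differentiating along the slice gives $\nabla Y=K+O(\kappa)$. A limit of $Y$ contradicts \eqref{E:notexact}.
\end{proof}

\section{Bubbles which Do Not Split: The Smooth Case}

From now on $k$ is fixed, and constants may depend on it. Take Fermi coordinates $(s,z)\in\R\times\R^4/\mathbb Z_k$ along the geodesic $\gamma$, with $s=\ell y$ on $\gamma$. Then
\begin{equation}\label{E:fermi}
G=ds^2+|dz|^2+H_s(z)+O(|z|^3),
\end{equation}
where $H_s$ is quadratic in $z$. Let $B_z$ be the flat Bianchi operator with only $z$ derivatives. The change of coordinates by the cubic vector field $-\frac1{12}|z|^2B_zH_s$ arranges that $B_zH_s=0$. The equation $\Ric(G)=0$ along $\gamma$ then reads $\Delta_zH_s=0$. All bounds are uniform in $s$, because $\R$ acts transitively on $\gamma$.

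Fix distinct real numbers $c_1,\dots,c_k$ with sum zero. For a path $\xi(s)$ in $\R^3\setminus\{0\}$, Appendix C provides a family $b_s$ of Gibbons--Hawking metrics with centers $c_j\xi(s)$ on a fixed smooth manifold $Z_k$. These metrics are all homothetic. Write $\bar z$ for the coordinate at infinity on $Z_k$, and $\bar r=1+|\bar z|$.

\begin{theorem}\label{T:resolve}
There is a nowhere zero solution $\xi\colon\R\to\R^3$ of a linear equation $\xi''=D(s)\xi$, with $D$ bounded, which has the following property. For each compact interval $I$ and all small $t>0$, the slab $\{y\in I\}$ has a resolution along $\gamma$ with a smooth metric $G_t$ such that:
\begin{enumerate}
\item[(a)] $G_t=G$ outside $\{|z|\le2\sqrt t\}$, and $|\Ric(G_t)|\le C_I\sqrt t$;
\item[(b)] on the remaining part, in the coordinates $s=t\bar s$ and $z=t\bar z$,
\[
t^{-2}G_t=d\bar s^2+b_{t\bar s}+O(t^2\bar r^2).
\]
The error term may be differentiated twice, and its constant depends on $I$.
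\end{enumerate}
\end{theorem}

\begin{proof}
Let $A$ and $S$ be the tensors \eqref{E:S} of the family $b_s$. Then
\[
\Ric(d\bar s^2+b_{t\bar s})=-t^2(S+|A|^2d\bar s^2).
\]
We cancel this term. For each fixed $s$, we look for a tensor $h_s$ on $(\R\times Z_k,d\bar s^2+b_s)$, independent of $\bar s$, with
\begin{equation}\label{E:inner}
Lh_s=S+|A|^2d\bar s^2,\qquad h_s=\tilde H_s+O(\bar r^{-1/2}).
\end{equation}
Here $\tilde H_s$ is $H_s(\bar z)$, cut off on a compact set. We have $L\tilde H_s=O(\bar r^{-4})$, because $\Delta_zH_s=0$. By Remark \ref{R:ale} of Appendix B, \eqref{E:inner} is solvable exactly when
\begin{equation}\label{E:solvable}
\int\langle S,\alpha_i\circ\omega^a\rangle=\int\langle L\tilde H_s,\alpha_i\circ\omega^a\rangle\qquad\text{for all }i,a .
\end{equation}
By Theorem \ref{T:moving}, the left side is $c_0c_i(\xi'')^a$. By Green's formula, the right side is a boundary term at infinity. It is bilinear in $H_s$ and the $\bar r^{-4}$ term of $\alpha_i$. By \eqref{E:dipole}, that term is linear in the center $c_i\xi$. So the right side is $c_0c_i(D(s)\xi)^a$, for a matrix $D(s)$ which depends only on $H_s$, and linearly.

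Thus \eqref{E:solvable} reduces to $\xi''=D\xi$. The map from $s$ and the initial data to $\xi(s)$ is a submersion $\R\times\R^6\to\R^3$, so its zero set has dimension four. Almost every solution is therefore nowhere zero, and we fix one.

We obtain $h_s$ depending smoothly on $s$, with the same form of estimate for its $s$ derivatives. By \eqref{E:S}, the operator $B$ annihilates the right side of the equation in \eqref{E:inner}. So $Bh_s$ is a harmonic $1$-form. It tends to zero at infinity because $B_zH_s=0$, and so it vanishes. By \eqref{E:lin}, $\Ric'(h_s)=Lh_s$.

Put $\bar G=d\bar s^2+b_{t\bar s}+t^2h_{t\bar s}$ for $\bar r\le3t^{-1/2}$. The terms of order $t^2$ in its Ricci tensor cancel. Each $\bar s$ derivative brings a factor $t$, so
\[
\Ric(\bar G)=O(t^3\bar r+t^4\bar r^2).
\]
Hence $t^2\bar G$ has Ricci curvature of norm $O(t\bar r)=O(\sqrt t)$. Where $\sqrt t\le|z|\le2\sqrt t$, \eqref{E:fermi} gives
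\[
G-t^2\bar G=O(|z|^3+\bar r^{-4}+t^2\bar r^{-1/2})=O(t^{3/2}),
\]
and each derivative costs at most $t^{-1/2}$. Interpolating there gives $G_t$.
\end{proof}

\section{Application to the Energy Identity}

By the Gauss--Bonnet formula, the energy of $Z_k$ is $E_k=32\pi^2(k-1/k)$. By Theorem \ref{T:string}(a) and (b), we can choose $k$ so large that
\begin{equation}\label{E:between}
E_k<\ell E_k+E_*<2E_k .
\end{equation}

\begin{theorem}\label{T:main}
For each $n\ge5$ there are complete smooth pointed $n$-manifolds with $\sup|\Ric_i|\to0$, converging without collapse to $\R^{n-4}\times\R^4/\Gamma$, such that $e=\ell E_k+E_*$ on the singular set, while every split bubble has energy $E_k$. In particular, \eqref{E:identity} fails almost everywhere on the singular set.
\end{theorem}

\begin{proof}
First let $n=5$.

\emph{The sequence.} Modify $y$ near $\gamma$ so that $y=s/\ell$ for small $|z|$. Its gradient and Hessian in $G$ remain bounded. By Theorems \ref{T:resolve} and \ref{T:moving}, once $t$ is small depending on $I$, we have in $G_t$
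\[
|\nabla y|\le C,\qquad|\nabla^2y|\le C\big(1+|\xi'|/|\xi|\big),
\]
with $C$ independent of $I$. Define $Y(y)$ by
\[
Y(0)=0,\qquad Y'(y)=\frac{|\xi|^2}{|\xi|^2+|\xi'|^2}(\ell y).
\]
Since $D$ is bounded, $Y''$ is bounded. Hence $|\nabla Y|+|\nabla^2Y|\le C$ in $G_t$. On each unit interval, the equation for $\xi$ gives $\sup(|\xi|^2+|\xi'|^2)\le C\int|\xi|^2$. So $Y\to\pm\infty$ as $y\to\pm\infty$.

For each $i$, apply Theorem \ref{T:resolve} on the compact interval $I_i=\{|Y|\le i^3\}$. On the interior of the slab put
\[
g_i=U^{-2}G_{t_i},\qquad U=i\,(1-i^{-6}Y^2).
\]
We take $t_i\to0$ so fast that all errors with constants depending on $I_i$ are negligible. The function $U$ is bounded and Lipschitz, and it vanishes on the boundary of the slab. So $g_i$ is complete. Moreover,
\[
|\Ric(g_i)|_{g_i}\le U^2|\Ric(G_{t_i})|+C\big(U|\nabla^2U|+|\nabla U|^2\big)\le C_{I_i}i^2\sqrt{t_i}+C/i\longrightarrow0 .
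\]
Use a fixed regular point of $N$ as base point. On balls of bounded $g_i$-radius we have $U/i\to1$, and the derivatives of $U$ contribute $O(1/i)$ to the curvature. For what follows we may therefore replace $g_i$ by $i^{-2}G_{t_i}$. By Theorem \ref{T:string}(c), the sequence converges to $\R\times\R^4/\Gamma$ without collapse.

\emph{The density.} On the resolved part, Theorem \ref{T:resolve}(b) shows that the curvature of $t^{-2}G_t$ is
\begin{equation}\label{E:innercurv}
\Rm(b_s)+O(t\bar r^{-5}+t^2),\qquad\bar r\le3t^{-1/2}.
\end{equation}
The error tends to zero in $L^2$ of each slice. So the resolved part has energy $E_k+o(1)$ per unit of $s$. The rest has energy $E_*+o(1)$ per unit of $y$, and the portion in $\{\rho>R\}$ tends to zero as $R\to\infty$. In dimension five, energy scales like length. Hence the energy measures of $g_i$ converge to $(\ell E_k+E_*)\mathcal H^1$ on the singular line.

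\emph{The bubbles.} On the resolved part put $\tau=t|\xi|^{1/2}$ and $\varrho=t(|\xi|+|x|)^{1/2}$, where $x$ is the Gibbons--Hawking coordinate of $b_s$. On the rest put $\varrho=d_G(\cdot,\gamma)$. By \eqref{E:innercurv} and Theorem \ref{T:string}(c), on these two parts we have respectively
\begin{equation}\label{E:twoscales}
\varrho^2|\Rm|\le C(\tau/\varrho)^4+o(1),\qquad
\varrho^2|\Rm|\le C\min(\varrho^2,\varrho^{-1/2}).
\end{equation}
For a large fixed $C$, each ball of radius $C\varrho$ has at most two thirds of the Euclidean volume. Indeed, it is close to a ball in $\R\times Z_k$ or in $N$ which is nearly centered on a singularity of order $k$.

Consider a bubble, with scales $\lambda_i$ measured in $G_{t_i}$. Move its base point to a regular point where the curvature is nonzero. We may then choose the approximating points so that $\lambda_i^2|\Rm|\ge c$ there. Balls of radius $c\lambda_i$ about them have almost Euclidean volume, so $\lambda_i\le C\varrho$. By \eqref{E:twoscales}, along a subsequence either $\lambda_i\sim\varrho\sim\tau$ or $\lambda_i\sim\varrho\sim1$. Up to scale, the bubble is $\R\times Z_k$ in the first case and $(N,G)$ in the second. The second is not split, by Theorem \ref{T:string}(d). So every split bubble has energy $E_k$, and \eqref{E:between} excludes \eqref{E:identity}.

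For $n>5$, take the product with $\R^{n-5}$. The density is unchanged. The bubble $\R^{n-5}\times N$ has only $n-5$ independent parallel fields, so it is not split.
\end{proof}

\begin{remark}
The rescalings $(N,i^{-2}G)$ are Ricci-flat orbifolds with $e=E_*>0$ and no split bubble at all. We do not know whether $N$ can be resolved by an exactly Ricci-flat metric.
\end{remark}

\appendix
\section{Hyperk\"ahler Spaces}

Let $L=\frac12\Delta_L=\frac12\nabla^*\nabla+\Rm*$ be half the Lichnerowicz Laplacian, and let $Bh=\dv h-\frac12d\tr h$. The linearized Ricci operator is
\begin{equation}\label{E:lin}
\Ric'(h)=Lh+\operatorname{sym}\nabla(Bh).
\end{equation}
On a Ricci-flat manifold, $2BL=\nabla^*\nabla B$.

For a metric $dy^2+b_y$, put $A=\frac12\partial_yb$. The normal, mixed and tangential parts of its Ricci tensor are
\begin{equation}\label{E:gauss}
-\partial_y\tr A-|A|^2,\qquad\dv A-d\tr A,\qquad\Ric(b)-\partial_yA+2A^2-(\tr A)A .
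\end{equation}
If each $b_y$ is Ricci-flat, and $A$ is trace free and divergence free, then
\begin{equation}\label{E:S}
\Ric=-S-|A|^2dy^2,\quad S=\partial_yA-2A^2,\quad\tr S=0,\quad\dv S=\tfrac12d|A|^2 .
\end{equation}
The last identity is the contracted Bianchi identity.

\subsection*{Gibbons--Hawking spaces}
For a circle bundle over a domain in $\R^3$ with connection $\theta$, write
\[
g[V,\theta]=V|dx|^2+V^{-1}\theta^2 .
\]
This metric is hyperk\"ahler if $d\theta=\pm*dV$. For the plus sign, the parallel self-dual forms are $\omega^a=dx^a\wedge\theta+V*dx^a$.

Take distinct centers $p_1,\dots,p_k$ with sum zero, and put $V_j=1/(2|x-p_j|)$ and $V=\sum V_j$. With circles of period $2\pi$, we get a smooth complete manifold asymptotic to $\R^4/\mathbb Z_k$. Its $L^2$ harmonic $2$-forms are spanned by the anti-self-dual forms
\[
\alpha_j=df_j\wedge\theta-V*df_j=d(f_j\theta)-*dV_j,\qquad f_j=V_j/V ;
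\]
see \cite{Ru,HHM}. At infinity,
\begin{equation}\label{E:dipole}
f_j=\frac1k+\frac{p_j\cdot x}{k|x|^2}+O(|x|^{-2}),
\end{equation}
so $\alpha_j$ decays like the inverse fourth power of the distance. Integrating the Euclidean identity $\Delta(Vf_if_j)=2V\nabla f_i\cdot\nabla f_j$ away from the centers gives
\begin{equation}\label{E:gram}
\int\langle\alpha_i,\alpha_j\rangle=4\pi^2(\delta_{ij}-1/k).
\end{equation}

\subsection*{The Atiyah--Hitchin manifold}
This is the moduli space of centered $2$-monopoles \cite{AH}. It is complete and hyperk\"ahler, and $SO(3)$ acts on it by isometries. We use two further facts.
\begin{enumerate}
\item Its end is $SO(3)$-equivariantly asymptotic to the quotient of $g[1-2/|x|,\theta_*]$ by an involution $\iota$, with exponentially small error in all derivatives. Here the circles have period $2\pi$ and $d\theta_*=*d(2/|x|)$. The involution covers $x\mapsto-x$ and reverses $\theta_*$. See \cite{GM,Fo}.
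\item It has no nonzero $L^2$ harmonic $2$-form. Its double cover has a one dimensional space of them, on which the deck transformation acts by $-1$. See \cite{Hi,HHM}.
\end{enumerate}

On a hyperk\"ahler $4$-manifold, every trace free symmetric tensor is uniquely $\sum\beta_a\circ\omega^a$, with $\beta_a$ anti-self-dual. Here $\circ$ is composition of endomorphisms. The operator $2L$ acts as the Hodge Laplacian on each $\beta_a$.

\begin{theorem}\label{T:liouville}
Let $Z$ be one of the complete spaces above, and let $R$ denote the distance from a point. Let $h$ be a symmetric $2$-tensor on $\R\times Z$, independent of the first variable, with $Lh=0$ and $h=O(R^{-1/2})$. If $Z$ is the Atiyah--Hitchin manifold, then $h=0$. If $Z$ is a Gibbons--Hawking space, then $h$ is a linear combination of the $\alpha_j\circ\omega^a$.
\end{theorem}

\begin{proof}
The trace of $h$ and its components along $\R$ are annihilated by $\nabla^*\nabla$, so they vanish by the maximum principle. Thus $h=\sum\beta_a\circ\omega^a$, where the Hodge Laplacian annihilates each $\beta=\beta_a$. Then $*d\beta$ is a harmonic $1$-form tending to zero, so it vanishes. By Theorem \ref{T:kato} with $n=4$,
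\[
-\Delta|\beta|^{1/2}\le C|\Rm||\beta|^{1/2},\qquad|\Rm|=O(R^{-3}).
\]
Take $a=4/5$ in the Atiyah--Hitchin case and $a=3/2$ in the other. On the end, replace $R$ by the radius of the asymptotic model. Far out, $R^{-a}$ and $R^{-1/8}$ are then positive supersolutions. Compare $|\beta|^{1/2}=O(R^{-1/4})$ with $CR^{-a}+\delta R^{-1/8}$, and let $\delta\to0$. We get $\beta=O(R^{-2a})$. So $\beta$ is an $L^2$ harmonic form.
\end{proof}

\section{Invertibility and the Maximum Principle}

We use the notation of Section 4. The operator $L$ is that of $G_0$.

\begin{theorem}\label{T:linear}
For small $\ep$, the operator $\hat Lh=Lh+(h,\hat o)\hat o$ is an isomorphism between the spaces of invariant tensors with norms $\|\cdot\|_2$ and $\|\cdot\|_0$. Moreover $\|h\|_2\le C\|\hat Lh\|_0$, with $C$ independent of $\ep$ and $\mu$.
\end{theorem}

\begin{proof}
Let $U_R=\{R\ep\le|x|\le1/R\}\cup\{|x|\ge R\}$, with $R$ large. On the first part, $G_0$ is close at scale $\rho$ to the flat metric of $\R\times\R^3\times S^1$. On the second part it is close to that of $\R\times\R^4/\Gamma$, and $|x|$ is a multiple of the squared radius. So the function $\psi=|x|^{-1/2}+|x|^{-1/4}$, which is comparable to $\rho^{-1/2}$, satisfies
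\begin{equation}\label{E:barrier}
-\Delta\psi\ge c\rho^{-5/2},\qquad\rho^2|\Rm|\le CR^{-1/2}\qquad\text{on }U_R .
\end{equation}

Suppose the estimate fails. Then there are $\ep_i\to0$ and $h_i$ with $\|h_i\|_2=1$ and $\|\hat Lh_i\|_0\to0$. By the Schauder estimates, $\sup\rho^{1/2}|h_i|\ge c>0$. We contradict this in three regions.

First, away from the equator, $h_i$ subconverges to some $h=O(\rho^{-1/2})$ with $Lh+(h,\hat o)\hat o=0$. The equator has codimension three, so the equation holds across it as distributions, and $h$ is smooth. Pairing with $o$ gives $(h,\hat o)=0$, and hence $Lh=0$. By Theorem \ref{T:liouville}, $h$ is a combination of the three tensors $\alpha_1\circ\omega^a$. The involution $\sigma$ preserves $\alpha_1$ and $\omega^1$, and reverses $\omega^2$ and $\omega^3$. So $h$ is a multiple of $o$, and $(h,\hat o)=0$ forces $h=0$.

Second, rescale lengths by $\ep_i^{-1}$ and the pointwise size of $h_i$ by $\ep_i^{1/2}$. Any limit on $\R$ times the Atiyah--Hitchin manifold vanishes, by Theorem \ref{T:liouville}. So for each fixed $R$, $\rho^{1/2}|h_i|\to0$ uniformly outside $U_R$ and on its boundary.

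Third, on $U_R$ the ordinary Kato inequality and \eqref{E:barrier} give
\[
-\Delta|h_i|\le\big(CR^{-1/2}+o(1)\big)\rho^{-5/2}.
\]
The functions $|h_i|$ and $\psi$ are invariant and tend to zero as $\rho\to\infty$. By the maximum principle, $|h_i|\le(CR^{-1/2}+o(1))\psi$. For large $R$ this is a contradiction.

It remains to prove surjectivity, for fixed $\ep$. Solve the Dirichlet problem for $\nabla^*\nabla$ on the sets $\{|x|\le j\}$, which are compact modulo $\mathbb Z\subset\R$. The solutions are invariant by uniqueness. The barrier $\psi$ bounds them in terms of the data and their supremum on $\{|x|\le R\}$. This supremum stays bounded as $j\to\infty$, since otherwise we would get a nonzero decaying solution of $\nabla^*\nabla h=0$. So $\nabla^*\nabla$ is an isomorphism. The operator $\hat L-\frac12\nabla^*\nabla$ is compact, because $\rho^2\Rm$ tends to zero at infinity in the scaled $C^{0,\alpha}$ norm. Thus $\hat L$ has index zero, and it is injective by the estimate.
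\end{proof}

\begin{remark}\label{R:ale}
The last paragraph also applies to $L$ on $\R\times Z_k$, for tensors independent of the first variable and with the same weights. So $L$ has index zero there. Its range is orthogonal to the kernel found in Theorem \ref{T:liouville}, and is therefore exactly the orthogonal complement of that kernel. In a smooth family of such metrics, the solution which is orthogonal to the kernel depends smoothly on the parameter.
\end{remark}

\section{Moving Centers}

The following is a form of Ruback's calculation \cite{Ru}. Let $\xi(s)\ne0$ be a smooth path in $\R^3$, and put $p_j(s)=c_j\xi(s)$.

\begin{theorem}\label{T:moving}
The Gibbons--Hawking spaces with centers $p_j(s)$ can be realized as a smooth family $b_s$ on one manifold $Z_k$, with the following properties. In a fixed coordinate $\bar z$ at infinity, $b_s$, $\omega^a$ and $x$ are asymptotic to those of the standard cone, with relative error $O(\bar r^{-4})$ locally uniformly in $s$. The tensor $A=\frac12\partial_sb$ is trace free and divergence free, $A=O(\bar r^{-4})$, and $|A|\le C|\xi'|/|\xi|$. For a universal constant $c_0\ne0$,
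\[
\int\langle S,\alpha_i\circ\omega^a\rangle=c_0\,c_i\,(\xi'')^a .
\]
\end{theorem}

\begin{proof}
Put $x_j=x-p_j(s)$. Let $F_j$ be the pullback of $*d(1/(2|x|))$ under $(s,x)\mapsto x_j$. Take the circle bundle with connection $\theta$ and curvature $\sum F_j$. It extends over the centers to a smooth $5$-manifold, whose slices are the given spaces.

Let $\nu$ be the horizontal lift of $\partial_s+w$, where $w=\sum f_jp_j'$. Near $p_j$, the field $w-p_j'$ is $V^{-1}$ times a smooth field. The horizontal lift of $V^{-1}\partial_a$ is the gradient of $x^a$. So $\nu$ is smooth, and we identify the slices by its flow.

Extend $\omega^a$ to the $5$-manifold as $\Omega^a=dx^a\wedge\theta+\sum V_j*dx_j^a$, where $*dx_j^1=dx_j^2\wedge dx_j^3$ and so on. Since $d(V_j*dx_j^a)=dx_j^a\wedge F_j$,
\[
d\Omega^a=-\sum(p_j')^a\,ds\wedge F_j .
\]
On a slice, $i_\nu\Omega^a=w^a\theta$, because $\sum V_j(w-p_j')=0$. Cartan's formula gives
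\[
\partial_s\omega^a=d(w^a\theta)-\sum(p_j')^aF_j=(\xi')^a\alpha,\qquad\alpha=\sum c_j\alpha_j .
\]
Together with $\partial_sx=w=O(|x|^{-1})$, this gives the asymptotics.

An anti-self-dual variation $\beta_a$ of the triple changes the metric by a universal nonzero multiple of $\sum\beta_a\circ\omega^a$. Hence
\[
A=c\,\alpha\circ J,\qquad J=\sum(\xi')^a\omega^a .
\]
This is trace free. It is divergence free because $\alpha$ is coclosed and $J$ is parallel. The bound on $|A|$ follows by scaling.

As an endomorphism, $S$ is the $s$ derivative of the endomorphism $A$. The endomorphisms $\alpha$ and $J$ commute, and their squares are scalars. Therefore
\[
S=c\sum(\xi'')^a\,\alpha\circ\omega^a+c\,(\partial_s\alpha)\circ J+(\text{a scalar}),
\]
where $\partial_s\alpha$ is the derivative of the $2$-form. The scalar is orthogonal to $\alpha_i\circ\omega^a$. The middle term contributes a multiple of $\int\partial_s\alpha\wedge\alpha_i$. Now $\alpha$ is the restriction of the smooth closed form $\tilde\alpha=\sum c_j(d(f_j\theta)-F_j)$. So $\partial_s\alpha=d(i_\nu\tilde\alpha)$, with $i_\nu\tilde\alpha=O(\bar r^{-3})$, and the integral vanishes by Stokes' theorem. The first term gives the claim, by \eqref{E:gram} and $\sum c_j=0$.
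\end{proof}

\end{document}
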